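\documentclass[11pt,leqno]{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Edit}{\operatorname{Edit}}
\newcommand{\LCS}{\operatorname{LCS}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Patrascu}{P\u{a}tra\c{s}cu}

\title{Superlogarithmic Cell-Probe Bounds for\\ Online Edit Distance Computation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that edit distance is harder to compute online than Hamming distance. Two strings over an alphabet of size $n$ arrive symbol by symbol, and their unit-cost edit distance must be reported after each of $n$ steps. In the cell-probe model with any polylogarithmic word size, this requires $\Omega(\log^2 n/(\log\log n)^3)$ probes per step. The bound is amortised, allows randomisation with bounded error, and also holds for the longest common subsequence. By contrast, the Hamming distance between windows on two streams has complexity $\Theta(\log n)$ at logarithmic word size, even when the streams advance independently.
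\end{abstract}

\section{Introduction}

We study the time needed to maintain the edit distance between two strings as they arrive. The edit distance $\Edit(X,Y)$ is the least number of single-symbol insertions, deletions and substitutions that turn $X$ into $Y$. Clifford, Jalsenius and Sach~\cite{CJS13} showed that online Hamming distance has cell-probe complexity $\Theta(\log n)$ when symbols and cells have $\Theta(\log n)$ bits. They pointed out that edit distance is believed to be the harder of the two measures, and that no proof of this was known.

We give an unconditional proof in the setting where both strings arrive online.

\begin{problem}[Online edit distance]\label{prob:edit}
There are two streams over an alphabet of size $n$. In each of $n$ steps, one symbol arrives on each stream. Before the next step we output the edit distance between the two strings received so far.
\end{problem}

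In other words, the task is to produce the main diagonal of the textbook dynamic programming table. Our main result is the following.

\begin{theorem}\label{thm:main}
In the cell-probe model with $w$ bits per cell, where $\log n\leq w\leq 2^{(\log n)^{1/3}}$, every algorithm for online edit distance has an input on which its expected amortised time per step is
\[
\Omega\left(\frac{\log^2 n}{\log^3 w}\right).
\]
This holds for randomised algorithms each of whose outputs is correct with probability at least $2/3$. The same bound holds if the output is the length of a longest common subsequence (LCS).
\end{theorem}

To our knowledge, this is the first superlogarithmic cell-probe lower bound for any online or dynamic version of edit distance or LCS. It uses only the operation of appending a symbol, so it applies to every data structure for incremental or fully dynamic string comparison.

To compare the two measures fairly we need a problem that contains both Problem~\ref{prob:edit} and the problem of~\cite{CJS13}, in which one string is fixed.

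\begin{problem}[Two windows]\label{prob:windows}
There are two streams over an alphabet of size $n$, each starting with $n$ copies of the same symbol. Further symbols arrive one at a time, on either stream and in any order. After each arrival we output the distance between the last $n$ symbols of one stream and the last $n$ symbols of the other.
\end{problem}

If one stream stops, we obtain the problem of~\cite{CJS13}, and with it their $\Omega(\log n)$ bound for Hamming distance. Appendix~\ref{app:hamming} shows that $O(\log n)$ probes still suffice when both streams move. If the streams alternate, we obtain Problem~\ref{prob:edit}, because a common prefix does not affect the edit distance. This gives the separation.

\begin{corollary}\label{cor:separation}
Let $w=\Theta(\log n)$. For algorithms that never err, the expected amortised cell-probe complexity of the two-window problem is $\Theta(\log n)$ for Hamming distance and $\Omega(\log^2 n/(\log\log n)^3)$ for edit distance.
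\end{corollary}

\subsection{Technical contributions}

The information transfer method~\cite{PD06}, used in~\cite{CJS13}, gives at most a constant number of probes per step at each of $\log n$ time scales. We need nearly $\log n$ probes at each scale. Moreover, consecutive edit distances differ by at most one, so we must obtain these probes from outputs that carry only one new bit each.

The first ingredient is an input on which edit distance does a great deal of work per symbol. One stream writes a random matrix row by row. The other repeatedly names $N$ rows and $N^2$ columns, using $O(N^2)$ symbols. The resulting edit distances reveal, for each named row, whether it is zero in all the named columns. The rows are drawn from many time scales and the same columns serve all of them. Each column symbol is therefore used against every scale at once.

The second ingredient is a general simulation lemma. We charge a probe according to the \emph{frequency} with which a random query reads that cell, instead of the time at which the cell was written. If few probes have frequency close to $1/S$, then a large batch of queries can be answered while revealing little about the queries and little about the last $S$ memory writes.

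The difficulty is a familiar one~\cite{LWY18,Ko26a}. A query also learns something when it finds that a cell has \emph{not} been written recently. We cannot afford to certify all such probes, and leaving them uncertified correlates the queries with the updates. We remove this correlation in stages. Independent training batches identify the cells that are likely to have been written, and those cells are handled explicitly. We then show that finding a recent write in an \emph{unlikely} cell lowers the mutual information between queries and updates. Mutual information cannot become negative, so such surprises are rare. Each stage halves their number.

Several underlying ideas are due to others. Naming the probes of a batch as an unordered set is due to \Patrascu{} and Thorup~\cite{PT06}. Geometric time scales, and averaging over the query time, go back to Fredman and Saks~\cite{FS89}. Our training step resembles correlation rounding~\cite{RT12}. Section~\ref{sec:information} is in the spirit of \Patrascu's bound for lopsided set disjointness~\cite{Pat11} and, like~\cite{Ko26c}, uses the fact that one message must serve a whole batch. The proof of Theorem~\ref{thm:main} is self-contained apart from standard facts of probability and information theory.

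\subsection{The cell-probe model}

In the cell-probe model~\cite{Yao81}, memory is an array of $w$-bit cells, each with an address of $O(w)$ bits. Everything that is kept from one step to the next must be stored in these cells. A step is charged for the cells it reads or writes, and all computation within the step is free. The algorithm may be non-uniform and may be told the number of the current step. Lower bounds in this model apply to the word RAM with the same word size.

Larsen~\cite{Lar12} proved an $\Omega((\log n/\log\log n)^2)$ bound for a dynamic problem whose answers have $\Theta(\log n)$ bits, and Weinstein and Yu~\cite{WY16} gave an amortised version. For one-bit answers, Larsen, Weinstein and Yu~\cite{LWY18} reached $\widetilde\Omega(\log^{3/2}n)$. Ko~\cite{Ko26a,Ko26b,Ko26c} reached $\Omega((\log n/\log\log n)^2)$ for multiphase problems, in which a query points to a long preprocessed object. A very recent preprint~\cite{RP26} obtains the same bound for range parity, against zero-error data structures. Boolean lower bounds of this order are therefore not new in themselves. However, we know of no reduction that carries any of them over to Problem~\ref{prob:edit}.

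\subsection{Limits of our bounds}

It matters that both strings arrive online. Suppose one string is fixed and built into the algorithm, and we ask for its least edit distance to a suffix of a stream. Then $O((\log^2 n)/w)$ amortised probes suffice~\cite{CJS15}, so at logarithmic word size that version cannot be separated from Hamming distance.

Our proof also uses an alphabet of polynomial size, as does the $\Omega(\log n)$ bound of~\cite{CJS13}. We prove nothing for constant alphabets.

Finally, we do not claim that Theorem~\ref{thm:main} is tight. It is a factor of $\log\log n$ below the largest bounds cited above. Going beyond $\log^2 n$ is open for every explicit dynamic problem with logarithmic word size; see~\cite{Ko26a} for a discussion of the obstacles.

\subsection{Previous results for edit distance computation}

The algorithm of Wagner and Fischer~\cite{WF74} solves Problem~\ref{prob:edit} in $O(n)$ time per step. Linear time per update is also possible when symbols are added at either end~\cite{LMS98,Tis07}, and near-linear time is possible under arbitrary edits~\cite{CKM20}. The near-quadratic offline lower bound of Backurs and Indyk~\cite{BI15} assumes the Strong Exponential Time Hypothesis, which recent manuscripts are reported to refute (see~\cite{Ko26b}).

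The closest unconditional result is due to Clifford, Jalsenius and Sach~\cite{CJS15}. For one fixed string and one stream over four symbols, they proved that edit distance and LCS need $\Omega(\sqrt{\log n}/(\log\log n)^{3/2})$ probes per output when $w=1$.

\section{Proof overview}\label{sec:overview}

Logarithms are to base two, and $n$ is assumed to be sufficiently large. We write $H$ for entropy, $I$ for mutual information, and $\LCS(X,Y)$ for the length of a longest common subsequence. Divergence means Kullback--Leibler divergence. Besides the chain rule and Pinsker's inequality, we use four standard facts.

\begin{enumerate}
\item[(F1)] If $Z$ is a function of $(A,F)$ or of $(B,F)$, then $I(A;B\mid F,Z)\leq I(A;B\mid F)$.
\item[(F2)] If $Z_1,Z_2,\dots$ are independent, then $\sum_i I(Z_i;F)\leq I(Z_1,Z_2,\dots;F)$.
\item[(F3)] If an event has probability $p$ under one distribution and at most $p'\leq1$ under another, then the divergence of the first from the second is at least $p\log(1/p')-1$. If $p=1$, it is at least $\log(1/p')$.
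\item[(F4)] Let $\xi_i\leq\chi_i$ be random bits with $\sum_i\E[\xi_i]=x$ and $\sum_i\E[\chi_i]\leq y$. Then $\sum_i H(\xi_i\mid\chi_i)\leq x\log(ey/x)$.
\end{enumerate}

For (F4), a bit with mean $p$ has entropy at most $p\log(e/p)$. The $i$th term is therefore at most $\E[\xi_i]\log(e\,\E[\chi_i]/\E[\xi_i])$, and the log-sum inequality gives the claim.

We divide the input into short \emph{rounds}. The work done in one round is a decision tree that reads the memory left by the earlier rounds. We imagine running $k$ independent choices of the next round, each on its own copy of that memory. We then bound, from above and from below, how much must be revealed about these $k$ choices in order to produce their outputs.

The upper bound has nothing to do with strings, and we state it in general terms. Let $A$ be a random \emph{history} with finitely many values, which determines the current memory. Let $A_0$ be a function of $A$ which determines an \emph{old} memory. Let $W$ be the set of cells on which the two memories differ.

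Let $q$ be a random \emph{query} with finitely many values, independent of $A$. It specifies a decision tree that reads at most $T$ cells of the current memory. The \emph{frequency} $\mu(c)$ of a cell $c$ is the expected number of times that $q$ reads $c$, conditioned on $A$. For a number $S$, define
\begin{equation}\label{eq:tau}
\tau(S)=\E\Bigg[\sum_{c\,:\;T^{-15}<S\mu(c)\leq T^{15}}\mu(c)\Bigg].
\end{equation}
This is the expected number of reads of cells whose frequency is close to $1/S$.

\begin{lemma}\label{lem:simulation}
Let $T\geq w$ be sufficiently large and suppose that $\E[|W|]\leq S$. Put $d=\lceil6\log T\rceil$ and $k=\lfloor S/T^{20d+8}\rfloor$, and suppose that $k\geq1$. Then there are $k$ independent copies $B=(B_1,\dots,B_k)$ of $q$, independent of $A$, and a random variable $\Pi$ that includes $A_0$, such that
\begin{enumerate}
\item[(a)] for every $b$, the run of $B_b$ on the current memory is determined by $(\Pi,B_b)$;
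\item[(b)] $I(A;\Pi\mid A_0)\leq S/T^3$;
\item[(c)] $I(A;B_b\mid\Pi)\leq T^{-4}$ for every $b$;
\item[(d)] $I(B;\Pi)=O\big(k\,(\tau(S)+1)\log^2T\big)$.
\end{enumerate}
\end{lemma}

Lemma~\ref{lem:simulation} is proved in Section~\ref{sec:simulation}. The next lemma, proved in Section~\ref{sec:hard}, gives the lower bound on $I(B;\Pi)$. A \emph{test} of a round is a bit that says whether a specified output of that round, if computed correctly, equals a specified number.

\begin{lemma}\label{lem:hard}
Let $w$ be as in Theorem~\ref{thm:main} and put $T=w^{10}$. There are integers $\lambda=O(\log^4 n)$, $m=\Theta(n/\lambda)$, $L=\Theta(\log n/\log w)$ and $K_1,\dots,K_L$, with
\[
K_1\geq n^{1/4},\qquad K_{i+1}=T^{30}K_i,\qquad K_L=o(m),
\]
and there is a random input, with the following properties for both edit distance and LCS.

The input consists of a fixed prefix, $m$ independent rounds $q_1,\dots,q_m$ of $2\lambda$ steps each, and a fixed suffix. For each round $x>K_L$ and each scale $i\in\{1,\dots,L\}$ there is a non-empty list of tests of round $x$, for which the following holds.

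Put $A=(q_1,\dots,q_{x-1})$, $A_0=(q_1,\dots,q_{x-1-K_i})$ and $S=TK_i$. Let $B$ consist of $k$ independent copies of $q_x$, independent of $A$, where $Sn^{-1/40}\leq k\leq S$. Let $\Pi$ include $A_0$ and satisfy (b) and (c) of Lemma~\ref{lem:simulation}. Suppose that for every $b$, when $B_b$ is used as round $x$, the tests on the list can be guessed from $(\Pi,B_b)$ with average error probability at most $10^{-4}$. Then
\[
I(B;\Pi)=\Omega(k\lambda\log n).
\]
\end{lemma}

These two lemmas give the main result.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Run a constant number of independent copies of the algorithm and take the majority answer, so that each output is wrong with probability at most $10^{-6}$. Use the random input of Lemma~\ref{lem:hard}. Choose a round $x>K_L$, a scale $i$ and a test on their list, each uniformly at random. By Markov's inequality we can fix the coins of the algorithm so that its expected cost grows by a factor of at most three and the chosen test is answered wrongly with probability at most $3\cdot10^{-6}$.

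Let $t_x$ be the expected number of probes in round $x$, and let $t$ be the average of $t_1,\dots,t_m$. If $t>\lambda\log^2 n$ we are done. Otherwise $t=O(\log^6 n)=o(T)$.

View round $x$ as a decision tree on the memory present at its start. Reads of cells that the round has itself written are answered internally. Cut the tree off after $T$ reads, and let it guess arbitrarily when this happens. Since $K_L=o(m)$, the cut-off occurs with probability at most $2t/T=o(1)$, on average over $x$. Similarly, the expected number of probes in the $K_i$ rounds before $x$ is at most $2K_it=o(TK_i)$, on average over $x$.

By Markov's inequality, at least half of the pairs $(x,i)$ therefore have both of the following properties. The truncated tree answers the tests with average error at most $10^{-4}$, and the $K_i$ rounds before $x$ change at most $TK_i$ cells in expectation.

For such a pair, apply Lemma~\ref{lem:simulation} to the truncated tree, with $A$, $A_0$ and $S=TK_i$ as in Lemma~\ref{lem:hard}. We have $T^{20d+8}=2^{O(\log^2w)}=n^{o(1)}$, so $k$ lies in the range required by Lemma~\ref{lem:hard}. By (a), the answers of the tree are determined by $(\Pi,B_b)$. Write $\tau_x$ for the function~\eqref{eq:tau} in round $x$. Comparing (d) with Lemma~\ref{lem:hard} gives
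\[
\tau_x(TK_i)=\Omega\left(\frac{\lambda\log n}{\log^2T}\right),
\]
where the additive constant in (d) is absorbed because the right-hand side tends to infinity.

For a fixed round $x$, the frequencies $\mu(c)$ do not depend on $i$. Since $K_{i+1}=T^{30}K_i$, the ranges of frequencies counted by $\tau_x(TK_1),\dots,\tau_x(TK_L)$ are disjoint. Hence $\sum_i\tau_x(TK_i)\leq t_x$. Summing over $x$, the expected total number of probes is
\[
\Omega\left(mL\cdot\frac{\lambda\log n}{\log^2T}\right)=\Omega\left(\frac{n\log^2n}{\log^3w}\right).\qedhere
\]
\end{proof}

\section{The hard instance}\label{sec:hard}

We now prove Lemma~\ref{lem:hard}. Set
\begin{gather*}
\beta=T^{30},\qquad L=\left\lfloor\frac{\log n}{4\log\beta}\right\rfloor,\qquad u=10\lceil\log n\rceil,\qquad N=uL,\\
\ell=N^2,\qquad \lambda=2\ell+2N,\qquad m=\left\lfloor\frac{n}{12\lambda}\right\rfloor,\qquad M=2\lambda m.
\end{gather*}
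Let $\sigma$ be the least multiple of $\ell$ that is at least $n^{1/4}$. Our matrix has $\sigma$ columns. A round will name $\ell$ columns and $N$ rows, with $u$ rows from each of the $L$ scales. Note that $\ell$ and $\lambda$ are $O(\log^4n)$, and hence $o(T)$.

\subsection{The two streams}

The alphabet contains the column symbols $1,\dots,\sigma$, two symbols $\alpha_o$ and $\omega_o$ for each row $o$, and three special symbols $\$$, $\#$ and $\diamond$. It also contains $4M$ further symbols, which form a string $P$ without repetitions. This makes fewer than $n$ symbols in all. The streams are
\begin{align*}
X&=\diamond^M\;P\;\;\$^\lambda Q_1\;\$^\lambda Q_2\cdots\$^\lambda Q_m,\\
Y&=P\;\$^M\;\;D,
\end{align*}
where each \emph{query string} $Q_x$ has length $\lambda$ and the \emph{data string} $D$ has length $M$. Both streams are then padded to length $n$ in any fixed way. The first $5M$ steps are the fixed prefix. In round $x$, the first stream receives $\$^\lambda Q_x$ and the second receives the next $2\lambda$ symbols of $D$.

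\paragraph{The data string.} The string $D$ lists rows $1,2,\dots$ and is cut off at length $M$. Row $o$ is
\[
\alpha_o\;\#^\lambda\;v_{o,1}v_{o,2}\cdots v_{o,\sigma}\;\#^\lambda\;\omega_o^{2N},
\]
padded with copies of $\#$ to the next multiple of $2\lambda$. Independently for each $o$ and $z$, the symbol $v_{o,z}$ is $\#$ with probability $1/\ell$, in which case we call $(o,z)$ a \emph{hole}. Otherwise $v_{o,z}=z$. Let $s$ be the number of rounds occupied by one row, so that $\sigma/(2\lambda)\leq s\leq\sigma$.

\paragraph{The scales.} For $i=1,\dots,L$, put $R_i=u\sigma\beta^i$ and $K_i=3sR_i$. Then $n^{1/4}\leq K_i\leq n^{3/4+o(1)}$, as Lemma~\ref{lem:hard} requires.

Consider a round $x>K_L$, and let $y\geq3R_L$ be the number of rows completed before it. The \emph{rows of scale $i$} are $y-2R_i+1,\dots,y-R_i$. Different scales have disjoint sets of rows. The rows of scale $i$ lie entirely within the $K_i$ rounds before $x$.

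\paragraph{The query strings.} For $x\leq K_L$, let $Q_x=\diamond^\lambda$. For $x>K_L$, split the rows of each scale into $u$ equal intervals and choose a uniformly random row from each. This gives rows $o_1<\dots<o_N$. Split the columns into $\ell$ equal intervals and choose a uniformly random column from each, giving $z_1<\dots<z_\ell$. All choices are independent. Put
\[
Q_x=\alpha_{o_1}\alpha_{o_2}\cdots\alpha_{o_N}\;\;z_1z_2\cdots z_\ell\;\;\omega_{o_N}^{2}\,\omega_{o_{N-1}}^{4}\cdots\omega_{o_1}^{2N}.
\]
Its length is $N+\ell+N(N+1)=\lambda$. Each round uses its own random choices, so the rounds are independent.

We say that row $o_j$ \emph{passes} if it has no hole in any of the columns $z_1,\dots,z_\ell$.

\subsection{Reading the tests from the outputs}

Fix a round $x>K_L$ and an index $j\in\{1,\dots,N\}$. Let $Q$ be the prefix of $Q_x$ that ends with the last copy of $\omega_{o_j}$. Consider the step at which $Q$ has just been received. At this step the two strings are $\diamond^MPX'$ and $PY'$, where
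\[
X'=\$^\lambda Q_1\cdots\$^\lambda Q_{x-1}\,\$^\lambda Q,\qquad Y'=\$^MD',
\]
and $D'$ is the prefix of $D$ of length $|X'|$. Put $g_j=\ell+2N+2-j$.

\begin{lemma}\label{lem:gadget}
We have $\LCS(Q,D')\leq g_j$, with equality if and only if row $o_j$ passes.
\end{lemma}

\begin{proof}
The symbols $\omega_o$ appear in decreasing order of $o$ in $Q$ and in increasing order in $D'$. A common subsequence therefore contains $\omega_o$ for at most one $o$. If it contains none, its length is at most $N+\ell<g_j$.

Otherwise it contains $\omega_{o_h}$ for one $h\geq j$, at most $2(N-h+1)$ times. Its $\alpha$-symbols must precede $\omega_{o_h}$ in $D'$, so they are among $\alpha_{o_1},\dots,\alpha_{o_h}$. Its length is thus at most $h+\ell+2(N-h+1)=g_h\leq g_j$.

Equality requires $h=j$, with $\alpha_{o_j}$ and all of $z_1,\dots,z_\ell$ matched. The column symbols are then matched inside row $o_j$, so that row passes. Conversely, if row $o_j$ passes, then
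\begin{equation}\label{eq:subsequence}
\alpha_{o_1}\cdots\alpha_{o_j}\;z_1\cdots z_\ell\;\omega_{o_j}^{2(N-j+1)}
\end{equation}
is a common subsequence of length $g_j$.
\end{proof}

The runs of $\$$ stop earlier query strings from interfering, and $P$ forces the two streams to be aligned at an offset of $M$. The next lemma makes this precise.

\begin{lemma}\label{lem:tests}
The following are equivalent:
\begin{enumerate}
\item[(i)] row $o_j$ passes;
\item[(ii)] $\LCS(\diamond^MPX',PY')=4M+x\lambda+g_j$;
\item[(iii)] $\Edit(\diamond^MPX',PY')=M+|Y'|-x\lambda-g_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:lcs}
\LCS(X',Y')=x\lambda+\LCS(Q,D').
\end{equation}
The right-hand side is attainable because $x\lambda\leq M$. For the other direction, a common subsequence consists of copies of $\$$ followed by other symbols. If there are no other symbols, its length is at most $x\lambda$. Otherwise, suppose the first of them comes from round $x'\leq x$. Then the subsequence has at most $x'\lambda$ copies of $\$$, at most $(x-x')\lambda$ symbols from $Q_{x'},\dots,Q_{x-1}$, and at most $\LCS(Q,D')$ symbols from $Q$. This proves~\eqref{eq:lcs}.

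The symbol $\diamond$ does not occur in $Y$, and a common prefix adds its length to the LCS. So (i) and (ii) are equivalent by Lemma~\ref{lem:gadget}.

Next we show that
\begin{equation}\label{eq:offset}
\Edit(\diamond^MPX',PY')=M+\Edit(X',Y').
\end{equation}
Deleting $\diamond^M$ shows that the left-hand side is at most the right-hand side, which is at most $M+|Y'|\leq3M$. Since $|P|=4M$, an optimal alignment must match some symbol of $P$ with its only copy in the other string. The parts to the left of this match differ in length by $M$, so they cost at least $M$. The parts to the right are $X'$ and $Y'$ with a common prefix, so they cost at least $\Edit(X',Y')$. This proves~\eqref{eq:offset}.

Every unmatched symbol of $Y'$ costs one edit, so $\Edit(X',Y')\geq|Y'|-\LCS(X',Y')$. By~\eqref{eq:lcs} and Lemma~\ref{lem:gadget}, this is at least $|Y'|-x\lambda-g_j$, and strictly more if row $o_j$ does not pass.

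Suppose that row $o_j$ passes. Align the first $(2x-1)\lambda\leq M$ symbols of $X'$ with the start of $\$^M$, position by position. This gives $x\lambda$ matches. Then match the subsequence~\eqref{eq:subsequence}. The unmatched symbols of $Q$ form one block of $\alpha$-symbols and one block of $\omega$-symbols, each of length at most $\lambda$. Align these, as substitutions, with the first and second run $\#^\lambda$ of row $o_j$. Insert all remaining symbols of $Y'$. No symbol of $X'$ is deleted, so the cost is exactly $|Y'|-x\lambda-g_j$. With~\eqref{eq:offset}, this shows that (i) and (iii) are equivalent.
\end{proof}

The step in question and the numbers in (ii) and (iii) depend only on $x$ and $j$. So the bit that says whether $o_j$ passes is a test of round $x$. The list for scale $i$ consists of the $u$ tests whose rows have scale $i$.

\subsection{Answering the tests reveals the columns -- the proof of Lemma~\ref{lem:hard}}\label{sec:information}

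Let $x$, $i$, $B$ and $\Pi$ be as in Lemma~\ref{lem:hard}, and write $R=R_i$. In this subsection, rows always have scale $i$, and we call $B_1,\dots,B_k$ queries. Since $S=3TsR$, the assumption on $k$ gives
\begin{equation}\label{eq:k}
n^{1/5}R\leq k\leq n.
\end{equation}

Let $V$ be the $R\times\sigma$ matrix with $V_{o,z}=1$ if $(o,z)$ is a hole and $V_{o,z}=0$ otherwise. Put $\nu(o,z)=\Pr[V_{o,z}=1\mid\Pi]$, and call the entry $(o,z)$ \emph{cleared} if $\nu(o,z)\leq1/(2\ell)$. We show that few entries are cleared, although a constant fraction of the queried entries are. We then show that this is possible only if $\Pi$ says a great deal about the queried columns.

\paragraph{Few entries are cleared.} The matrix $V$ is a function of $A$ and is independent of $A_0$. By (b),
\[
I(V;\Pi)=I(V;\Pi\mid A_0)\leq S/T^3\leq3R\sigma/T^2.
\]
For $\nu\leq p$, the divergence of a bit with mean $\nu$ from a bit with mean $p$ is at least $(p-\nu)^2/(2p)$. Hence $I(V_{o,z};\Pi)$ is at least $1/(8\ell)$ times the probability that $(o,z)$ is cleared. By (F2), the expected number of cleared entries is at most $8\ell\,I(V;\Pi)=o(R\sigma)$.

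Call a column \emph{dense} if more than $R/100$ of its entries are cleared. The expected number of dense columns is $o(\sigma)$.

\paragraph{Many queried entries are cleared.} Choose, uniformly and independently, an index $b\in\{1,\dots,k\}$, one of the $u$ rows of $B_b$, and an index $r\in\{1,\dots,\ell\}$. Let $o$ be the chosen row and $z$ the $r$th column of $B_b$. Let $\gamma=1$ if the guess is that $o$ passes, and $\gamma=0$ otherwise. Let $h$ be the number of holes of row $o$ in the $\ell$ columns of $B_b$.

The variable $h$ is binomial with parameters $\ell$ and $1/\ell$, so $\Pr[h=0]\geq1/3$ and $\E[h^2]\leq2$. Thus $\Pr[\gamma=1]\geq1/3-10^{-4}$. By the Cauchy--Schwarz inequality,
\[
\E[\gamma V_{o,z}]=\frac{\E[\gamma h]}{\ell}\leq\frac{\sqrt{\E[h^2]\cdot\Pr[\gamma=1,\,h>0]}}{\ell}\leq\frac{0.015}{\ell}.
\]

Now replace $V$ by a fresh sample from its distribution given $\Pi$. This turns $\E[\gamma V_{o,z}]$ into $\E[\gamma\,\nu(o,z)]$. By (c) and Pinsker's inequality, it changes the distribution of $(V,B_b,\Pi)$ by at most $T^{-2}$ in total variation. Therefore $\E[\gamma\,\nu(o,z)]\leq0.016/\ell$. It follows that with probability at most $0.032$ we have $\gamma=1$ while $(o,z)$ is not cleared. So $(o,z)$ is cleared with probability at least $0.3$.

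Say that a query \emph{covers} a column if at least $u/10$ of its rows are cleared in that column. We have shown that the expected fraction of the rows of $B_b$ that are cleared in column $z$ is at least $0.3$. Hence
\begin{equation}\label{eq:covers}
\Pr[B_b\text{ covers }z]\geq0.2.
\end{equation}

\paragraph{Dense columns are rarely queried.} The number of queries that contain a given column is binomial with mean $k\ell/\sigma$. This mean is at least $n^{1/5}$, by~\eqref{eq:k} and $R\geq\sigma$. By the Chernoff bound, with probability $1-o(1)$ no column is in more than $2k\ell/\sigma$ queries. In that case each column accounts for at most a $2/\sigma$ fraction of the pairs $(b,r)$. Consequently
\begin{equation}\label{eq:dense}
\Pr[z\text{ is dense}]=o(1).
\end{equation}

\paragraph{Other columns are rarely covered.} Let $\mathcal O$ be the list of the rows of all $k$ queries. Call $\mathcal O$ \emph{spread} if, for every set $J$ of at most $R/100$ rows, fewer than $R$ queries have $u/10$ or more rows in $J$.

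For a fixed $J$, the number of rows of one query that lie in $J$ is a sum of independent bits with mean at most $u/100$. By the Chernoff bound it reaches $u/10$ with probability at most $(e/10)^{u/10}\leq1/n$. Since $k\leq n$, the probability that $\mathcal O$ is not spread is at most
\[
2^R\binom kR n^{-R}\leq(2e/R)^R=o(1).
\]
If $\mathcal O$ is spread, then every column that is not dense is covered by fewer than $R$ queries.

\paragraph{Completing the proof.} Consider the event that $\mathcal O$ is spread, $z$ is not dense, and $B_b$ covers $z$. This event is determined by $(\Pi,\mathcal O,b,z)$. By~\eqref{eq:covers} and~\eqref{eq:dense}, its probability is at least $0.19$.

Suppose instead that $z$ is drawn afresh from the $r$th interval of columns. Then $(b,z)$ is a uniform pair, independent of $(\Pi,\mathcal O)$, and the event has probability at most $R/k\leq n^{-1/5}$.

Write $z_{b,r}$ for the $r$th column of $B_b$. The divergence between these two distributions of $(\Pi,\mathcal O,b,r,z)$ is the average of $I(z_{b,r};\Pi,\mathcal O)$ over $b$ and $r$. By (F3), this average is at least $0.038\log n-1$. The columns $z_{b,r}$ are independent of each other and of $\mathcal O$. Writing $Z$ for the list of all of them, (F2) gives
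\[
I(B;\Pi)\geq I(Z;\Pi\mid\mathcal O)=I(Z;\Pi,\mathcal O)\geq k\ell\,(0.038\log n-1).
\]
Since $\lambda\leq4\ell$, Lemma~\ref{lem:hard} follows.\qed

\section{A simulation with little correlation}\label{sec:simulation}

It remains to prove Lemma~\ref{lem:simulation}. We return to the general setting of that lemma, and put
\[
\eta=T^{-14},\qquad r_a=T^{20(d-a)}\quad(a=0,\dots,d).
\]
Call a cell \emph{heavy} if $\mu(c)>T^{15}/S$. The frequencies sum to at most $T$, so there are at most $S/T^{14}$ heavy cells.

A \emph{batch} is a list of $2k$ independent copies of $q$. All batches below are independent of each other and of $A$. A \emph{slot} is a pair $(j,c)$, where $j\in\{1,\dots,T\}$ and $c$ is a cell. We order the slots first by $j$ and then by $c$.

For a given batch, let $p_{j,c}=1$ if some query of the batch, run on the current memory, reads $c$ as its $j$th cell. Otherwise let $p_{j,c}=0$. The slot is a \emph{hit} if $p_{j,c}=1$ and $c\in W$.

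\subsection{The structure of the transcripts}

For each level $a=0,\dots,d$ we define three objects:
\begin{itemize}
\item a \emph{record} $\Gamma_a$, which is a function of $A$ and of some training batches;
\item a set of cells $C_a$, which is determined by $\Gamma_a$;
\item a rule that gives each batch $F$ a \emph{transcript} $\tr_a(F)$, which is a function of $(A,\Gamma_a,F)$.
\end{itemize}
The record $\Gamma_{a+1}$ will extend $\Gamma_a$, and $C_{a+1}$ will contain $C_a$. To begin with, $C_0$ is empty, and $\Gamma_0$ consists of $A_0$ and the addresses and current contents of the heavy cells.

Once $\Gamma_{a+1}$ has been defined, we put, for a batch $F$ not used in $\Gamma_{a+1}$,
\[
\pi_a(j,c)=\Pr\big[c\in W\;\big|\;\Gamma_{a+1}\text{ and the entries of $\tr_a(F)$ before slot }(j,c)\big].
\]
This is a fixed function of the values that it is conditioned on.

\paragraph{Transcripts.} The slot $(j,c)$ is \emph{announced} at level $a$ if, for some $a'<a$, we have $\pi_{a'}(j,c)\geq\eta$ and $c\notin C_{a'+1}$. The transcript $\tr_a(F)$ has one entry for each slot. The entry is empty if $c$ is heavy. Otherwise it contains
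\begin{enumerate}
\item whether the slot is a hit, and if it is, the current content of $c$;
\item the bit $p_{j,c}$, if $c\in C_a$;
\item the current content of $c$, if the slot is announced at level $a$.
\end{enumerate}
Given $A_0$, the current content of $c$ determines whether $c\in W$. We will use two further observations.

\begin{enumerate}
\item[(O1)] Given $\Gamma_a$, the entries of $\tr_a(F)$ before a slot determine the corresponding entries of $\tr_{a'}(F)$ for all $a'<a$. They therefore determine whether that slot is announced at level $a$. This follows by induction over the slots, since the conditions in items 2 and 3 only become weaker as the level rises.
\item[(O2)] Given $\Gamma_0$ and a query of $F$, the entries for the slots $(j',c)$ with $j'<j$ determine the first $j-1$ cell contents that the query sees, and hence its $j$th address. Indeed, a cell that it reads is heavy, or is reported as a hit, or still has its old content.
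\end{enumerate}

\paragraph{Training.} To pass from level $a$ to level $a+1$, take $r_a$ new batches. Starting from $\Gamma_a$, reveal their level-$a$ transcripts one after another, entry by entry. For each cell $c$, the conditional probability that $c\in W$ is a martingale during this process. Say that a batch \emph{suspects} $c$ if this probability is at least $\eta$ just before one of the slots $(j,c)$ of that batch.

By Doob's maximal inequality, the probability that some batch suspects $c$ is at most $\Pr[c\in W]/\eta$. So the expected number of suspected cells is at most $S/\eta$. We can therefore fix a non-random index $\theta_a\in\{1,\dots,r_a\}$ such that the expected number of cells suspected for the first time by batch $\theta_a$ is at most $S/(\eta r_a)$.

Let $\Gamma_{a+1}$ consist of $\Gamma_a$ and the first $\theta_a-1$ of these transcripts. Let $C_{a+1}$ consist of $C_a$ and the cells suspected by the first $\theta_a-1$ batches. Since $r_d=1$, we have $\Gamma_{d+1}=\Gamma_d$. This completes the construction.

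\begin{lemma}\label{lem:training}
We have $\E[|C_d|]\leq dS/\eta$. For a batch not used in $\Gamma_a$, the expected number of cells with a slot announced at level $a$ is at most $2S/(T^6r_a)$.
\end{lemma}

\begin{proof}
Each level adds at most $S/\eta$ cells to $C_d$ in expectation, which gives the first claim.

For the second, let $F$ be the batch and let $a'<a$. The triple $(A,\Gamma_{a'+1},F)$ has the same distribution as it would if $F$ were training batch number $\theta_{a'}$ of level $a'$. So the expected number of cells $c\notin C_{a'+1}$ with $\pi_{a'}(j,c)\geq\eta$ for some $j$ is at most $S/(\eta r_{a'})$. Finally, $\sum_{a'<a}1/r_{a'}\leq2/(T^{20}r_a)$.
\end{proof}

\subsection{Unlikely hits reduce the correlation}

Let $B^*$ be one more batch, not used in any training. Call a slot $(j,c)$ of $B^*$ \emph{open} at level $a$ if $c$ is not heavy, $c\notin C_a$, and the slot is not announced at level $a$. Define $\epsilon_a\leq1$ so that the expected number of open hits at level $a$ is $2kT\epsilon_a$, and put $\epsilon_{d+1}=0$.

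For $a<d$, the definitions give
\begin{equation}\label{eq:nested}
(j,c)\text{ is open at level }a+1\quad\Longrightarrow\quad(j,c)\text{ is open at level $a$, and }\pi_a(j,c)<\eta.
\end{equation}
In particular $\epsilon_{a+1}\leq\epsilon_a$. The next lemma is the main step of the proof. Only open slots can correlate $A$ with $B^*$, and the hits that remain open at the next level work against this correlation.

\begin{lemma}\label{lem:potential}
For $a=0,\dots,d$,
\[
I\big(A;B^*\mid\Gamma_{a+1},\tr_a(B^*)\big)\leq2kT\left(\epsilon_a\log\frac e{\epsilon_a}-\epsilon_{a+1}\log\frac1\eta\right).
\]
\end{lemma}

\begin{proof}
Reveal $\tr_a(B^*)$ entry by entry. Let $\mathcal F$ consist of $\Gamma_{a+1}$ and the entries revealed so far, and follow the quantity $I(A;B^*\mid\mathcal F)$. It starts at zero, because $B^*$ is independent of $(A,\Gamma_{a+1})$.

Consider the next slot $(j,c)$, and fix a value of $\mathcal F$. By (O1), this determines which of the cases below applies. By (O2), the bit $p_{j,c}$ is now a function of $B^*$. If $c$ is heavy, nothing is revealed, so suppose that it is not.

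If $c\in C_a$, reveal $p_{j,c}$ first. The rest of the entry is then a function of $A$. By (F1), the mutual information does not increase.

If $c\notin C_a$ and the slot is announced, reveal the content of $c$ first. This is a function of $A$, and the rest of the entry is then a function of $B^*$. Again the mutual information does not increase.

If the slot is open, first reveal the bit $\xi$ that says whether it is a hit. The rest of the entry is then a function of $A$. By the chain rule, revealing $\xi$ changes the mutual information by
\[
I(A;\xi\mid B^*)-I(A;\xi),
\]
where everything is conditioned on the fixed value of $\mathcal F$. The first term is at most $H(\xi\mid p_{j,c})$.

For the second term, condition on $\xi=1$. Then $A$ certainly satisfies $c\in W$, an event whose probability was $\pi_a(j,c)$. Mutual information is the expected divergence of the conditional distribution from the unconditional one, so (F3) gives
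\[
I(A;\xi)\geq\Pr[\xi=1]\cdot\log\frac1{\pi_a(j,c)}.
\]

Now let $\xi_{j,c}$ be the bit that says whether $(j,c)$ is an open hit at level $a$. Averaging over $\mathcal F$ and summing over the slots, we find that the final mutual information is at most
\[
\sum_{j,c}H(\xi_{j,c}\mid p_{j,c})\;-\;\E\Bigg[\sum_{j,c\,:\;\xi_{j,c}=1}\log\frac1{\pi_a(j,c)}\Bigg].
\]
At most $2kT$ of the bits $p_{j,c}$ are one, so (F4) bounds the first sum by $2kT\epsilon_a\log(e/\epsilon_a)$. Every term of the second sum is non-negative. If $a<d$, then by~\eqref{eq:nested} each open hit at level $a+1$ contributes at least $\log(1/\eta)$ to it.
\end{proof}

Let $\Pi^*=(\Gamma_d,\tr_d(B^*))$.

\begin{corollary}\label{cor:correlation}
We have $I(A;B^*\mid\Pi^*)\leq kT^{-4}$.
\end{corollary}

\begin{proof}
Mutual information is non-negative, so Lemma~\ref{lem:potential} gives
\[
14\,\epsilon_{a+1}\log T\leq\epsilon_a\log(e/\epsilon_a).
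\]
While $\epsilon_a>T^{-6}$, we have $\log(e/\epsilon_a)\leq7\log T$, and hence $\epsilon_{a+1}\leq\epsilon_a/2$. The sequence never increases and $d\geq6\log T$, so $\epsilon_d\leq T^{-6}$.

The function $\epsilon\log(e/\epsilon)$ is increasing on $[0,1]$. Lemma~\ref{lem:potential} with $a=d$ therefore gives $I(A;B^*\mid\Pi^*)\leq14kT^{-5}\log T\leq kT^{-4}$.
\end{proof}

\subsection{The information revealed -- the proof of Lemma~\ref{lem:simulation}}

\paragraph{Information about the history.} Let $\mathcal B$ be the list of all batches, including $B^*$. It is independent of $A$, so
\[
I(A;\Pi^*\mid A_0)\leq I(A;\Pi^*\mid A_0,\mathcal B)\leq H(\Pi^*\mid A_0,\mathcal B).
\]

Given $A_0$ and $\mathcal B$, we encode $\Pi^*$ as follows. First list the heavy cells and their contents, using $O(wS/T^{14})$ bits. Then go through the transcripts in order, slot by slot. Write down the content of a cell the first time that it is read or announced within each transcript. By (O1) and (O2), a decoder knows when to expect the next $w$ bits and can reconstruct every entry.

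There are at most $r_a$ transcripts of level $a$. By Lemma~\ref{lem:training}, the expected length of the encoding is at most
\[
O\left(\frac{wS}{T^{14}}\right)+w\sum_{a=0}^dr_a\left(2kT+\frac{2S}{T^6r_a}\right).
\]
We have $w\leq T$, $\sum_ar_a\leq2T^{20d}$ and $kT^{20d}\leq S/T^8$. The length is therefore $O(dS/T^5)$, and
\begin{equation}\label{eq:history}
I(A;\Pi^*\mid A_0)\leq S/T^4.
\end{equation}

\paragraph{Information about the queries.} Since $B^*$ is independent of $(A,\Gamma_d)$,
\[
I(B^*;\Pi^*)\leq I(B^*;\Pi^*,A)\leq H\big(\tr_d(B^*)\mid A,\Gamma_d\big).
\]
Let $U$ be the set of cells of $W\cup C_d$ that are not heavy. It is determined by $(A,\Gamma_d)$, and $\E[|U|]\leq S+dST^{14}\leq ST^{15}$. Given $(A,\Gamma_d)$, induction over the slots shows that $\tr_d(B^*)$ is determined by the bits $p_{j,c}$ with $c\in U$.

Let $\kappa$ be the expected number of ones among these bits. As $B^*$ is independent of $(A,U)$, we have $\kappa\leq2k\,\E[\sum_{c\in U}\mu(c)]$. The cells with $\mu(c)\leq T^{-15}/S$ contribute at most $1$ to this expectation. All other cells of $U$ are counted in~\eqref{eq:tau}. Hence $\kappa\leq2k(\tau(S)+1)$.

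Apply (F4), with $\chi_{j,c}$ the indicator of $c\in U$ and with $\xi_{j,c}=p_{j,c}\chi_{j,c}$. This gives
\[
I(B^*;\Pi^*)\leq\kappa\log\frac{eST^{16}}{\kappa}\leq\kappa\log\frac{ST^{16}}k+k\log e,
\]
where we used $\kappa\log(ek/\kappa)\leq k\log e$. Since $S/k\leq2T^{20d+8}$, we conclude that
\begin{equation}\label{eq:queries}
I(B^*;\Pi^*)=O\big(k\,(\tau(S)+1)\log^2T\big).
\end{equation}

\paragraph{From the batch to its queries.} Write $B^*=(B'_1,\dots,B'_k,B_1,\dots,B_k)$, and let $B=(B_1,\dots,B_k)$. By Corollary~\ref{cor:correlation} and the chain rule, there is an $h\in\{0,\dots,k-1\}$ such that
\[
I(A;B'_{h+1}\mid\Pi^*,B'_1,\dots,B'_h)\leq T^{-4}.
\]
Put $\Pi=(\Pi^*,B'_1,\dots,B'_h)$. We check the four properties.

Property (a) follows from (O2). For (b), the chain rule, \eqref{eq:history} and Corollary~\ref{cor:correlation} give
\[
I(A;\Pi\mid A_0)\leq I(A;\Pi^*\mid A_0)+I(A;B^*\mid\Pi^*)\leq S/T^3.
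\]

For (c), the variable $\Pi^*$ depends on $B^*$ only through the bits $p_{j,c}$, which do not change when the queries are permuted. Exchanging $B'_{h+1}$ with $B_b$ therefore preserves the joint distribution, so $I(A;B_b\mid\Pi)\leq T^{-4}$ for every $b$.

For (d), independence of the queries gives $I(B;\Pi)=I(B;\Pi^*\mid B'_1,\dots,B'_h)\leq I(B^*;\Pi^*)$, and we apply~\eqref{eq:queries}. This proves Lemma~\ref{lem:simulation}, and with it Theorem~\ref{thm:main}.\qed

\appendix

\section{Hamming distance between two windows}\label{app:hamming}

We solve Problem~\ref{prob:windows} for Hamming distance with $O(\log n)$ amortised probes. The method adapts the doubling idea of~\cite{CEPP11,CJS13}.

Number the arriving symbols of the two streams $X[1],X[2],\dots$ and $Y[1],Y[2],\dots$. Let all earlier positions hold the initial symbol. Let $h(a,b)$ be the Hamming distance between the windows of length $n$ that end at $X[a]$ and $Y[b]$. We call $a-b$ the \emph{diagonal} of $(a,b)$. Along a diagonal, the difference $h(a+1,b+1)-h(a,b)$ depends only on
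\[
X[a+1],\quad Y[b+1],\quad X[a+1-n]\quad\text{and}\quad Y[b+1-n].
\]

Suppose that the streams have received $a$ and $b$ symbols. The \emph{$j$-summary} of this state consists of the values $h(a-p,b)$ and $h(a,b-p)$ for $0\leq p\leq2^j$. It has one value on every diagonal within distance $2^j$ of the current one. Put $J=\lceil\log n\rceil$. We store the last $O(n)$ symbols of each stream and one $j$-summary for each $j=0,\dots,J$.

After arrival number $t$, we recompute the $j$-summary for every $j\leq J$ such that $2^j$ divides $t$, in decreasing order of $j$. For $j=J$ we read the stored symbols and compute the summary directly, using $O(2^J)$ probes.

For $j<J$, the stored $(j+1)$-summary is at most $2^j$ arrivals old. It therefore has a value on every diagonal that we need, at distance $O(2^j)$ along that diagonal from the value we want. All the symbols needed to move along these diagonals have already arrived, and they lie within $O(2^j)$ positions of the ends of the two windows. We read these symbols and the $(j+1)$-summary, and write the new $j$-summary, using $O(2^j)$ probes.

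Each $j$ thus costs $O(1)$ probes per arrival on average, for a total of $O(\log n)$. The required output $h(a,b)$ is part of the $0$-summary.

\end{document}
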